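\documentclass{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\bF{{\mathbb F}}
\newcommand\bN{{\mathbb N}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fm{{\mathfrak m}}
\newcommand\ve{\varepsilon}
\newcommand\Id{{\mathds{1}}}
\newcommand\osc{\operatorname{osc}}
\newcommand\dist{\operatorname{dist}}
\newcommand\id{\operatorname{id}}
\newcommand\jet{{\mathsf j}}

\begin{document}

\title[Expanding maps without complexity conditions]{Multidimensional expanding maps with singularities: no complexity condition in the analytic case}
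\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
I show that a piecewise expanding map with finitely many real-analytic inverse branches, defined on semianalytic sets, has a finite, non-zero number of ergodic absolutely continuous invariant measures, each exponentially mixing up to a period. This holds in every dimension and requires no bound on the complexity of the singularities. The derivative and the distortion may be unbounded. I also show that existence fails for piecewise $\cC^\infty$ maps.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
On the interval, a piecewise smooth expanding map with finitely many branches always has an absolutely continuous invariant probability measure (a.c.i.m.) \cite{LY}. In higher dimension the general theorems ask for more: the expansion must prevail over the cutting produced by the discontinuities. Liverani's theorem \cite[Theorem 1]{Li}, which is my starting point, allows unbounded derivatives and expresses this requirement by a sum along short segments (his hypothesis {\bf 3}). Other versions bound angles, multiplicities or the pressure of the boundary \cite{GB,Sa,Bu1,BMD,Th,Es,BC}. Such conditions hold generically \cite{Bu1,Co}, but for a given map they may be false or very hard to check.

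The requirement has been removed in two cases: for piecewise analytic maps of the plane, by Buzzi \cite{Bu2} and Tsujii \cite{Ts2}, and for piecewise affine maps on polyhedra, by Tsujii \cite{Ts3}. In the opposite direction, for each finite $r$ there are piecewise $\cC^r$ expanding maps of the plane with no a.c.i.m. \cite{Ts1,Bu3}. As far as I know, two cases had remained undecided: analytic maps in dimension $d\geq 3$, and $\cC^\infty$ maps.

Here I settle both. Theorem \ref{thm:main} gives the ergodic conclusions of Liverani's theorem for all piecewise analytic expanding maps, in any dimension. The boundaries may have cusps, cone points and tangencies of any order, and the derivative may blow up on them. Theorem \ref{thm:smooth} shows that ``analytic'' cannot be replaced by ``$\cC^\infty$''.

The main step is an improvement of Ruelle's inequality for measures that charge the singularities: their entropy falls short of the sum of the Lyapunov exponents by at least the logarithm of the minimal expansion (Lemma \ref{lem:entropy}). That a pressure gap at the boundary leads to an a.c.i.m.\ is an idea of Buzzi \cite{Bu1}, see also \cite{BMD}. The new point is that the gap is automatic. To prove it I describe an orbit infinitely close to the singularities by a chain of ideals of analytic germs, and show that entropy is produced only along vector fields preserving these ideals.

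\section{The class of maps}
Let $\Omega\subset[0,1]^d$ be open and non-empty, and let $m$ denote Lebesgue measure. I consider maps $T:\Omega\to\overline\Omega$ with the following three properties.
\begin{enumerate}[{\bf 1.}]
\item\label{c:1} $\Omega$ is a finite disjoint union of open sets $\Omega_a$, $a\in\cA$, and $T$ maps each $\Omega_a$ diffeomorphically onto a semianalytic set $U_a$.\footnote{That is, near each point of $\bR^d$ the set $U_a$ is a finite union of sets defined by finitely many real-analytic equations and strict inequalities.}
\item\label{c:2} The inverse branch $\phi_a:U_a\to\Omega_a$ extends to a real-analytic map on a neighborhood of $\overline U_a$.
\item\label{c:3} There is $N\geq1$ such that $\sup\|(DT^N)^{-1}\|<1$.
\end{enumerate}
\begin{rem}
The Jacobian $J_a=|\det D\phi_a|$ may vanish on $\partial U_a$, so neither the derivative nor the distortion of $T$ need be bounded. The usual setting, in which the $\Omega_a$ are semianalytic and the branches of $T$ extend to analytic diffeomorphisms of larger sets, is a special case. Since $\partial\Omega\subset\cup_a\phi_a(\partial U_a)$ is a null set, the set $\Omega_\infty$ of points whose orbit never leaves $\Omega$ has full measure in $\Omega$.
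\end{rem}
Functions on $\Omega$ are extended by zero, $\|\cdot\|_p$ is the norm of $L^p(m)$, and $BV$ is the space of functions of bounded variation on $\bR^d$ that vanish outside $\Omega$. I write $C$ for constants that depend only on the data fixed at that point. The transfer operator
\[
\cL h=\sum_{a\in\cA}\Id_{U_a}\,J_a\cdot h\circ\phi_a
\]
satisfies $\int f\,\cL h=\int f\circ T\cdot h$ and is a contraction of $L^1$. It will act on the space of Keller \cite{Ke} and Saussol \cite{Sa},
\[
V=\{h\in L^1(\Omega)\;:\;|h|_V<\infty\},\qquad |h|_V=\sup_{0<\ve\leq1}\ve^{-1}\int_{\bR^d}\osc(h,B(x,\ve))\,dx,
\]
where $\osc$ is the essential oscillation and the norm is $\|h\|_V=\|h\|_1+|h|_V$. Its basic properties, among them $V\subset BV\cap L^\infty$, are recalled in Appendix \ref{sec:app}.

\begin{thmm}\label{thm:main}
Let $T$ satisfy {\bf\ref{c:1}--\ref{c:3}}. There are probability densities $h_1,\dots,h_q\in V$, disjoint open sets $W_1,\dots,W_q$ covering almost all of $\Omega$, a permutation $\pi$ of $\{1,\dots,q\}$, and constants $C>0$, $\sigma<1$ with the following properties. Each $h_i$ vanishes outside $W_i$ and is uniformly positive on some ball, $\cL h_i=h_{\pi(i)}$, and
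\begin{equation}\label{eq:decay}
\left|\int f\circ T^n\cdot h-\sum_{i=1}^q\int_{W_i}h\cdot\int f\,h_{\pi^n(i)}\right|\leq C\sigma^n\|h\|_{BV}\|f\|_{d}
\end{equation}
for all $h\in BV$, $f\in L^d(\Omega)$ and $n\in\bN$.

In particular, $T$ has one ergodic a.c.i.m.\ for each cycle of $\pi$, and no others. Each of them is exponentially mixing up to a finite period. Their basins are open mod $0$ and cover almost all of $\Omega$.
\end{thmm}

\begin{thmm}\label{thm:smooth}
There is a map $T:\Omega\to\overline\Omega=[0,1]\times[-\frac12,\frac12]$ with the following properties.
\begin{enumerate}[(i)]
\item $\Omega$ is a finite disjoint union of domains $\{\alpha<x<\beta,\ u(x)<y<v(x)\}$, where $u,v\in\cC^\infty([\alpha,\beta])$ and $u<v$ on $(\alpha,\beta)$.
\item On each domain, $T$ is the restriction of a $\cC^\infty$ diffeomorphism of $\bR^2$ with $\|(DT)^{-1}\|\leq\frac23$.
\item For almost every $z$, the measures $\frac1n\sum_{k<n}\delta_{T^kz}$ converge to $\delta_{(0,0)}$.
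\end{enumerate}
In particular, $T$ has no a.c.i.m.
\end{thmm}
Taking the product with doubling maps gives an example in every dimension $d\geq2$.

\begin{rem}
Theorem \ref{thm:main} does not contain \cite[Theorem 1]{Li}, which covers $\cC^2$ maps with countably many branches. It replaces all the quantitative hypotheses of that theorem, except expansion, by analyticity and finiteness of the partition. Theorem \ref{thm:smooth} shows that no such result holds in the smooth category. Unlike the argument of \cite{Li}, mine is not effective: it gives no value for $q$, $C$ or $\sigma$.
\end{rem}

\subsection{Two examples}
The map $T(x,y)=(a\sqrt x,by+\sqrt x)\bmod 1$ is treated in \cite{Li} for $a,b>6$. Its inverse branches are polynomial and are defined on polygons. The matrix $(DT)^{-1}$ is bounded and triangular, with diagonal entries $2\sqrt x/a$ and $1/b$. So Theorem \ref{thm:main} applies for all $a>2$, $b>1$.

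The second example explains why I do not work in $BV$. On $(0,1)^4$ set $u=y-(xz)^{1/3}$, $A(x,y,z,w)=(18x,3y,\frac32z,\frac32w)$ and
\[
W(\alpha,\beta,\gamma)=\{0<x<\alpha,\ 0<w<\beta,\ 0<z<\gamma,\ 0<u<w\}.
\]
On $W(\frac1{20},\frac1{20},\frac1{20})$ let $T=A$ where $u<w/2$, and let $T$ be $A$ followed by $y\mapsto y-w$ where $u>w/2$. Complete the definition by homotheties of ratio $2$ on small semialgebraic pieces. Then {\bf\ref{c:1}--\ref{c:3}} hold, and both branches send their half of $W(\alpha,\beta,\gamma)$ onto $W(18\alpha,\frac32\beta,\frac32\gamma)$.

The set $W(t,t,t^2)$ lies in $[0,2t]^4$ and meets each coordinate line in an interval, so its indicator $h$ has $\|h\|_{BV}\leq Ct^3$. The projection of $W(\alpha,\beta,\gamma)$ along $z$ has volume at least $\frac34\alpha\beta(\alpha\gamma)^{1/3}$, a quantity which is multiplied by $81$ at each step. Hence, for $18^nt\leq\frac1{20}$,
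\[
\|\cL^nh\|_{BV}\geq\tfrac34\,(2\cdot81/\det A)^nt^3=\tfrac34\left(\tfrac43\right)^nt^3 .
\]
Thus the norm of $\cL^n$ on $BV$ grows exponentially, and no power of $T$ satisfies the hypotheses of \cite{Li}. Nevertheless \eqref{eq:decay} holds.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Lemma \ref{lem:LY} provides $\theta<1$ such that
\begin{equation}\label{eq:LY}
\|\cL^nh\|_V\leq C\theta^n\|h\|_V+C\|h\|_1 .
\end{equation}
The unit ball of $V$ is compact in $L^1$, so $\cL$ is quasi-compact on $V$ by \cite{He}. Let $\Pi$ be the finite rank spectral projector for the eigenvalues of modulus one. Increasing $\theta$, we have $\|\cL^n(1-\Pi)\|_V\leq C\theta^n$.

Since $V$ is dense in $L^1(\Omega)$, \eqref{eq:LY} also shows that a ball of $V$ attracts, in $L^1$, the orbit of every density. By \cite{LLY}, a Markov operator with a compact attractor of this kind is asymptotically periodic. That is, there are densities $h_1,\dots,h_q$ with disjoint supports, a permutation $\pi$ and bounded functionals $c_i$ on $L^1$ such that $\cL h_i=h_{\pi(i)}$ and $\cL^n(h-\sum_ic_i(h)h_i)\to0$ in $L^1$. The $h_i$ are periodic, so they belong to $V$ and to the range of $\Pi$. It follows that $\Pi h=\sum_ic_i(h)h_i$.

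By Lemma \ref{lem:V} we may take $h_i$ lower semicontinuous. Then $A_i=\{h_i>0\}\cap\Omega$ is open and $h_i$ is uniformly positive on a ball. If $p$ is the order of $\pi$, then $T^pA_i\subset A_i$ mod $0$, so the open sets $W_i=\cup_nT^{-np}A_i$ are disjoint. Moreover $\int_{W_i}h=\lim_n\int_{A_i}\cL^{np}h=c_i(h)$. As $\sum_ic_i(h)=\int h$, the $W_i$ cover almost all of $\Omega$.

To obtain \eqref{eq:decay} we must bound $\cL^n(1-\Pi)h$ in $L^{d'}$, where $d'=\frac d{d-1}$. Take a grid of cubes $Q$ of side $\delta\leq1$ and let $h_Q$ be the mean of $h$ on $Q$. Write
\[
h=\bar h+\sum_Qe_Q,\qquad \bar h=\sum_Qh_Q\Id_{Q\cap\Omega},\qquad e_Q=(h-h_Q)\Id_{Q\cap\Omega}.
\]
The Poincar\'e--Sobolev inequality gives $\sum_Q\|e_Q\|_{d'}\leq C\|h\|_{BV}$. By Lemma \ref{lem:geo}, $\|\Id_{Q\cap\Omega}\|_V\leq C$, hence $\|\bar h\|_V\leq C\delta^{-d}\|h\|_1$. By H\"older's inequality and \eqref{eq:LY},
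\[
\|\cL^ne_Q\|_{d'}\leq\|\cL^n\Id_{Q\cap\Omega}\|_\infty^{1/d}\|e_Q\|_{d'}\leq C(\theta^n+\delta^d)^{1/d}\|e_Q\|_{d'},
\]
while $\|\cL^n\Pi e_Q\|_{d'}\leq C\|e_Q\|_1\leq C\delta\|e_Q\|_{d'}$. Altogether,
\[
\|\cL^n(1-\Pi)h\|_{d'}\leq C(\theta^n\delta^{-d}+\theta^{n/d}+\delta)\|h\|_{BV}.
\]
The choice $\delta=\theta^{n/(d+1)}$ gives \eqref{eq:decay}. The last assertions of the theorem follow, since every invariant density $h$ equals $\sum_ic_i(h)h_i$.
\end{proof}

\section{Lasota-Yorke inequality}\label{sec:LY}
\begin{lem}\label{lem:LY}
If $T$ satisfies {\bf\ref{c:1}--\ref{c:3}}, then \eqref{eq:LY} holds, for some $\theta<1$, for all $h\in V$ and $n\in\bN$.
\end{lem}
I begin with one iterate. Let $\Lambda=\max_a\sup_{U_a}\|D\phi_a\|$. If $B(x,\ve)\subset U_a$, then, $J_a$ being Lipschitz,
\[
\osc(J_a\cdot h\circ\phi_a,B(x,\ve))\leq J_a(x)\osc(h,B(\phi_ax,\Lambda\ve))+C\ve\|h\|_\infty .
\]
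The points whose $\ve$-ball meets $\partial U_a$ have measure at most $C\ve$, by Lemma \ref{lem:geo}. Integrating and changing variables, we get\footnote{If $\Lambda\ve>1$, bound the oscillation by $2\Lambda\ve\|h\|_\infty$.}
\begin{equation}\label{eq:one}
|\cL h|_V\leq\Lambda|h|_V+C\|h\|_\infty .
\end{equation}
In particular $\cL$ is bounded on $V$, so it suffices to prove Lemma \ref{lem:LY} for $T^N$. That map again satisfies {\bf\ref{c:1}} and {\bf\ref{c:2}}, so I will assume $N=1$.

Next, cut each $U_a$ by a fine grid and by the zero sets of the analytic functions that describe it in each cube. This removes a null set from $\Omega$ and brings the map to the following form, which is kept in this section and the next.
\begin{itemize}
\item $U_a=\{z\in B_a:g_{a,i}(z)>0,\ 1\leq i\leq\kappa\}$, where the $g_{a,i}$ are analytic on an open ball $B_a\supset\overline U_a$.
\item There are $\lambda>1$ and $r_0>0$ such that $\phi_a$ is holomorphic, with $\|D\phi_a\|\leq\lambda^{-1}$, on the complex $2r_0$-neighborhood of $U_a$.
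\end{itemize}
For $z\in\Omega_\infty$ write $z_k=T^kz$ and define $a_k=a_k(z)$, $k\geq1$, by $z_{k-1}\in\Omega_{a_k}$. Thus $z_k\in U_{a_k}$, and $\cL^nh(y)=\sum_{T^nz=y}J^{(n)}(z)h(z)$ with $J^{(n)}(z)=\prod_{k=1}^nJ_{a_k}(z_k)$. The following estimate takes the place of a complexity condition. It is proved in Section \ref{sec:entropy}.

\begin{lem}\label{lem:pressure}
Let $\eta\in[0,1]$ and $\rho_n\to0$. Let $\cB_n$ be the set of $z\in\Omega_\infty$ such that $\dist(z_k,\partial U_{a_k})\leq\rho_n$ for at least $\eta n$ values of $k\in\{1,\dots,n\}$. Then
\[
\limsup_{n\to\infty}\frac1n\log\|\cL^n\Id_{\cB_n}\|_\infty\leq-\eta\log\lambda .
\]
In particular, taking $\eta=0$, the norm $\|\cL^n1\|_\infty$ grows subexponentially.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:LY}]
By Lemma \ref{lem:geo} there is $Q_0\geq1$ such that, for each $x$, at most $Q_0$ pairs $(a,u)$ satisfy $\dist(u,U_a)\leq r_0$, $\phi_a(u)=x$ and $J_a(u)\neq0$. Fix $\eta>0$ so small that $\sum_{i\leq\eta n}\binom niQ_0^i\leq\lambda^{n/4}$ for all $n$. Let $n$ be large and $\rho=\rho_n=\lambda^{-n/(2d)}$. For a Lebesgue typical $y$, split the sum defining $\cL^nh(y)$ into three parts.

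The preimages $z\in\cB_n$ contribute at most $\lambda^{-\eta n}e^{o(n)}\|h\|_\infty$, by Lemma \ref{lem:pressure}.

The preimages with $J_{a_k}(z_k)<\sqrt\rho$ for some $k\leq n$ contribute at most
\[
\sum_{k=1}^n\|\cL^{n-k}1\|_\infty\cdot\#\cA\,\sqrt\rho\cdot\|\cL^{k-1}1\|_\infty\|h\|_\infty\leq\lambda^{-n/(4d)}e^{o(n)}\|h\|_\infty .
\]

Let $z$ be one of the remaining preimages. For $u\in B(y,\rho)$ put $u_n=u$ and $u_{k-1}=\phi_{a_k}(u_k)$. This need not be an orbit of $T$, but it is well defined and $|u_k-z_k|<\lambda^{k-n}\rho$. Therefore $J_{a_k}(u_k)\geq(1-C\lambda^{k-n}\sqrt\rho)J_{a_k}(z_k)$, and the map $\phi_z:u\mapsto u_0$ has Jacobian at least $\frac12J^{(n)}(z)$. Also $|h(z)|\leq h^+(u_0)$, where $h^+(x)$ is the essential supremum of $|h|$ on $B(x,\lambda^{-n}\rho)$. By the area formula, the third part is at most
\[
C\rho^{-d}\sum_z\int_{B(y,\rho)}|\det D\phi_z|\;h^+\circ\phi_z=C\rho^{-d}\int h^+(x)\,\#\{(z,u):\phi_z(u)=x\}\,dx .
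\]
To count the pairs $(z,u)$, rebuild the sequence $(a_k,u_k)$ from $u_0=x$. If $\dist(z_k,\partial U_{a_k})>\rho$, then $u_k\in U_{a_k}$. So $u_{k-1}\in\Omega_{a_k}$ and $u_k=Tu_{k-1}$, and there is no choice to make. At the other times, which are fewer than $\eta n$, there are at most $Q_0$ choices. Hence there are at most $\lambda^{n/4}$ pairs. Since $\int h^+\leq\|h\|_1+\lambda^{-n}|h|_V$, the third part is at most $C\lambda^{3n/4}(\|h\|_1+\lambda^{-n}|h|_V)$.

Recalling that $\|h\|_\infty\leq C\|h\|_V$, we have found $\theta_0\in(\lambda^{-1},1)$ such that
\[
\|\cL^nh\|_\infty\leq C\theta_0^n\|h\|_V+C\lambda^n\|h\|_1\qquad\text{for all }n.
\]
Iterating \eqref{eq:one}, with $\Lambda\leq\lambda^{-1}$, gives the same bound for $\|\cL^nh\|_V$. Fix $n$ for which the first coefficient is less than $\frac12$ and iterate once more, using $\|\cL h\|_1\leq\|h\|_1$. This yields \eqref{eq:LY}.
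\end{proof}

\section{Entropy at the singularities}\label{sec:entropy}
A limit of orbits may lie on the singularities, and then it forgets how it approached them. I restore this information by recording the ratios of the values of the functions $g_{a,i}$.

Let $\cP=\bZ\times\{1,\dots,\kappa\}$. Consider the compact metrizable space of all
\[
\omega=\big((a_n,x_n)_{n\in\bZ},\,(r_{pq})_{p,q\in\cP}\big),\qquad a_n\in\cA,\quad x_n\in\overline U_{a_n},\quad r_{pq}\in[0,\infty],
\]
with the shift $S$, which advances all time indices by one. To $z\in\Omega_\infty$ associate a point $\iota(z)$ with
\[
(a_n,x_n)=(a_n(z),z_n),\qquad r_{(n,i),(k,j)}=\frac{g_{a_n,i}(z_n)}{g_{a_k,j}(z_k)}\qquad(n,k\geq1),
\]
the other coordinates being arbitrary. Let $X=\bigcap_l\overline{\bigcup_{k\geq l}S^k\iota(\Omega_\infty)}$. This is a compact invariant set, on which $x_{n-1}=\phi_{a_n}(x_n)$ for all $n$. Put $J(\omega)=J_{a_0}(x_0)$ and $\Sigma=\{x_0\in\partial U_{a_0}\}$, and let $\alpha$ be the partition according to $a_0$.

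\begin{lem}\label{lem:entropy}
Let $\mu$ be an ergodic $S$-invariant probability measure on $X$. Set $\chi=\log\lambda$ if $\mu(\Sigma)>0$, and $\chi=0$ otherwise. Then
\[
h_\mu(S,\alpha)+\int\log J\,d\mu\leq-\chi .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:pressure}]
This is Misiurewicz's argument for the variational principle \cite[Theorem 9.10]{Wa}. Choose $y_n\in\Omega_\infty$ with $Z_n:=\cL^n\Id_{\cB_n}(y_n)\geq\frac12\|\cL^n\Id_{\cB_n}\|_\infty$, ignoring the $n$ for which this norm vanishes. Set
\[
\nu_n=Z_n^{-1}\sum_{z\in\cB_n\cap T^{-n}y_n}J^{(n)}(z)\,\delta_{\iota(z)},\qquad\mu_n=\frac1n\sum_{k=1}^nS^k_*\nu_n .
\]
Distinct preimages of $y_n$ have distinct words $a_1\dots a_n$, so
\[
\log Z_n=H_{\nu_n}\Big(\bigvee_{k=1}^nS^{-k}\alpha\Big)+n\int\log J\,d\mu_n .
\]
Take a subsequence that realizes $\limsup\frac1n\log Z_n$ and along which $\mu_n\to\mu$. Then $\mu$ is invariant and is carried by $X$. The atoms of $\alpha$ are open and closed, and $\log J$ is upper semicontinuous. Hence
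\[
\limsup_n\frac1n\log Z_n\leq h_\mu(S,\alpha)+\int\log J\,d\mu .
\]
For each $\delta>0$, the closed set $\{\dist(x_0,\partial U_{a_0})\leq\delta\}$ has $\mu_n$-measure at least $\eta$ for large $n$. So $\mu(\Sigma)\geq\eta$, and the ergodic components of $\mu$ that charge $\Sigma$ have total weight at least $\eta$. Now apply Lemma \ref{lem:entropy} to each component.
\end{proof}

The rest of the section proves Lemma \ref{lem:entropy}. We may assume that $\log J$ is integrable. Throughout, I restrict to an invariant Borel set of full measure, which is shrunk when needed, and on which $J(S^n\omega)>0$ for all $n$.

Let $\cO_x$ be the ring of germs of real-analytic functions at $x$, and $\fm$ its maximal ideal. Let $\jet^Kf$ be the class of $f$ modulo $\fm^K$, identified by translation with a polynomial of degree less than $K$. The ring $\cO_x$ is Noetherian, which gives the two following facts \cite[\S8]{Mat}.
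\begin{itemize}
\item (Krull) Every ideal satisfies $I=\bigcap_K(I+\fm^K)$.
\item (Artin--Rees) If $\cN\subset\cN'$ are finitely generated modules, there is $c$ such that $\cN\cap\fm^K\cN'\subset\fm^{K-c}\cN$ for all $K\geq c$.
\end{itemize}

\subsection{The ideals of an orbit}
Fix $\omega$ and write $x=x_0$. For $n\in\bZ$ let $\tau_n:(\bR^d,x)\to(\bR^d,x_n)$ be the germ of analytic diffeomorphism which follows the orbit. For $n>0$ it is the local inverse of $\phi_{a_1}\circ\dots\circ\phi_{a_n}$, and for $n<0$ it is $\phi_{a_{n+1}}\circ\dots\circ\phi_{a_0}$. For $p=(n,i)$ put $F_p=g_{a_n,i}\circ\tau_n\in\cO_x$.

By the definition of $X$, there are points $z^l\to x$ in $\Omega_\infty$ such that, for all $p,q$,
\[
F_p(z^l)>0\ \text{ for large }l,\qquad F_p(z^l)/F_q(z^l)\to r_{pq},
\]
and such that $z^l\in\Omega_{a_1}$ for large $l$ and $Tz^l\to x_1$. Define
\[
I_q=\text{the ideal generated by }\{F_p:r_{pq}<\infty\},\qquad\ell_q(f)=\lim_{l\to\infty}\frac{f(z^l)}{F_q(z^l)}\quad(f\in I_q).
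\]
The limit exists and depends only on $\omega$, because $\ell_q(\sum u_pF_p)=\sum u_p(x)r_{pq}$. Note that $\ell_q(F_q)=1$ and that $\ker\ell_q$ is an ideal containing $\fm I_q$. The ideals $I_q$ are totally ordered by inclusion. If $I_p=I_q$, then $0<r_{pq}<\infty$ and $\ell_q=r_{pq}\ell_p$. From now on the functionals are considered up to a positive factor.

\begin{lem}\label{lem:ideals}
The pairs $(I_q,\ell_q)$ can be listed, with repetitions, as $(I_\gamma,\ell_\gamma)_{\gamma\geq1}$ in such a way that:
\begin{enumerate}[(a)]
\item the jets of $(I_\gamma,\ell_\gamma)$ depend measurably on $\omega$, and $\tau_1$ carries the $\gamma$-th pair of $\omega$ to the $\gamma$-th pair of $S\omega$;
\item if $\mu(\Sigma)>0$, then $I_1\subset\fm$;
\item $x$ and the list of pairs determine $(a_1,x_1)$.
\end{enumerate}
\end{lem}
\begin{proof}
The germ $\tau_1$ carries the set of pairs of $\omega$ to that of $S\omega$, and it preserves the numbers $\dim\jet^KI$. Give the label $(K,e)$ to the smallest ideal $I$ of the chain with $\dim\jet^KI\geq e$, if there is a smallest one.

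Every ideal $I$ of the chain receives a label. This is clear if $I$ is the least element. Otherwise, by Noetherianity, the smaller elements of the chain have a greatest element $I'$. By Krull's theorem $\jet^KI'\neq\jet^KI$ for some $K$, and we can take $e=\dim\jet^KI$.

The space $\jet^KI_q$ is spanned by countably many measurable vectors. So the event that a given label is used is measurable and invariant, and has probability $0$ or $1$. Enumerating the labels that are almost surely used gives (a).

If $\omega\in\Sigma$, then $F_q(x)=0$ for some $q=(0,i)$. Then $1\notin I_q$, since $1/F_q(z^l)\to\infty$. So, if $\mu(\Sigma)>0$, one of the invariant events $\{I_\gamma\subset\fm\}$ has positive measure, hence full measure. Listing that label first gives (b).

Finally, suppose that $\omega$ and $\omega'$ have the same $x$ and the same list, and let $w^l\to x$ be the sequence attached to $\omega'$. Each germ $F=F_{(1,i)}$ of $\omega$ lies in some $I_\gamma$ with $\ell_\gamma(F)>0$. Reading this at $\omega'$, we get $F(w^l)>0$ for large $l$. Hence $\tau_1(w^l)\in U_{a_1}$, where $\tau_1$ and $a_1$ refer to $\omega$. So $w^l\in\Omega_{a_1}$ and $Tw^l=\tau_1(w^l)\to x_1$, which proves (c).
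\end{proof}

\subsection{Vector fields preserving the ideals}
Fix $s\geq1$. In this subsection $\gamma$ ranges over $\{1,\dots,s\}$. Call $K\geq2$ \emph{admissible} at $\omega$ if $I_\gamma\cap\fm^K\subset\ker\ell_\gamma$ for each $\gamma$. This means that
\[
\Theta_\gamma=\jet^K\{f\in I_\gamma:\ell_\gamma(f)\geq0\}
\]
is a closed half-space of the vector space $\jet^KI_\gamma$. Let $\bF$ be the compact manifold of $s$-tuples of half-spaces of subspaces of the polynomials of degree less than $K$. Representing a half-space by the orthogonal projector on its span and by its inner unit normal, we embed $Y=\bR^d\times\bF$ in some $\bR^{\bar d}$. Set
\[
y=y(\omega)=(x,\Theta)\in Y,\qquad\Theta=(\Theta_1,\dots,\Theta_s).
\]
A local analytic diffeomorphism $\psi$ acts smoothly on $Y$, by $x\mapsto\psi(x)$ and $f\mapsto f\circ\psi^{-1}$. By Lemma \ref{lem:ideals}(a), $y(S^n\omega)=\tau_n\cdot y(\omega)$.

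Let $\cD$ be the $\cO_x$-module of germs of analytic vector fields at $x$. For $v\in\cD$, let $v\cdot y\in T_yY$ be the derivative of $(\id+tv)\cdot y$ at $t=0$. It is linear in $v$ and depends only on $\jet^Kv$. The differential of the action of $\psi$ sends it to $(\psi_*v)\cdot(\psi\cdot y)$. Moreover,
\begin{equation}\label{eq:trivial}
v\cdot y=0\quad\text{if $v(x)=0$ and $v$ preserves all the $\jet^KI_\gamma$ and $\jet^K\ker\ell_\gamma$.}
\end{equation}
Define the module and the vector space
\[
M_K=\{v\in\cD:vI_\gamma\subset I_\gamma+\fm^K\text{ for all }\gamma\},\qquad E(\omega)=\{v\cdot y:v\in M_K\}.
\]
Since $\fm I_\gamma\subset\ker\ell_\gamma$, \eqref{eq:trivial} gives
\begin{equation}\label{eq:linear}
(fv)\cdot y=f(x)\,(v\cdot y)\qquad(f\in\cO_x,\ v\in M_K).
\end{equation}

The next lemma compares volumes in $E(\omega)$ with exterior products taken in $\bR^d$.

\begin{lem}\label{lem:wedge}
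Every large enough $K$ is almost surely admissible. For such $K$ there is a measurable function $1\leq\Gamma<\infty$ such that, for almost all $\omega$, all $j\geq1$ and all $v_1,\dots,v_j\in M_K$,
\begin{equation}\label{eq:wedge}
|(v_1\cdot y)\wedge\dots\wedge(v_j\cdot y)|\leq\Gamma(\omega)\,\|\jet^K(v_1\wedge\dots\wedge v_j)\|.
\end{equation}
Here $v_1\wedge\dots\wedge v_j\in\bigwedge^j\cD$ is a germ of $j$-vector field. In particular $\dim E\leq d$.
\end{lem}
\begin{proof}
First fix $\omega$. Let $M=\{v\in\cD:vI_\gamma\subset I_\gamma\text{ for all }\gamma\}$, and let $\cN_j\subset\bigwedge^j\cD$ be the submodule generated by the products of $j$ elements of $M$. Choose finitely many generators of each $I_\gamma$, and let $\Phi$ send $v\in\cD$ to the collection of the classes $vf\bmod I_\gamma$, with $f$ running over these generators. Then $\Phi$ is $\cO_x$-linear, its kernel is $M$, and $M_K$ is the preimage of $\fm^K$ times the target. By the Artin--Rees lemma there is $c\geq1$ such that, for all $\gamma$, all $j$ and all $K\geq c$,
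\begin{equation}\label{eq:AR}
I_\gamma\cap\fm^c\subset\fm I_\gamma,\qquad\cN_j\cap\fm^c\textstyle\bigwedge^j\cD\subset\fm\cN_j,\qquad M_K\subset M+\fm^{K-c}\cD .
\end{equation}
Let $K\geq2c$. The first inclusion shows that $K$ is admissible.

Consider the following finite family of linear functionals $\vartheta$ on $M$: the components of $v(x)$, and the numbers $\ell_\gamma(vf)$, with $f$ in a finite set of generators of the ideal $\ker\ell_\gamma$. If they all vanish, then $v\cdot y=0$ by \eqref{eq:trivial}. So $v\cdot y$ is a linear function of them, and for $v_i\in M$ the left side of \eqref{eq:wedge} is bounded by a constant times the largest of the $j\times j$ minors $|\det(\vartheta_k(v_i))|$.

By the definition of $\ell_\gamma$, each functional has the form $\vartheta(v)=\lim_l\langle\vartheta^l,v(z^l)\rangle$ for suitable covectors $\vartheta^l$. Thus each minor equals
\[
\lim_{l\to\infty}\langle\vartheta^l_1\wedge\dots\wedge\vartheta^l_j,P(z^l)\rangle,\qquad P=v_1\wedge\dots\wedge v_j .
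\]
This limit exists for every $P\in\cN_j$ and defines a linear functional which vanishes on $\fm\cN_j$. By \eqref{eq:AR} it factors through the finite dimensional space $\jet^c\cN_j$. So the left side of \eqref{eq:wedge} is at most $C_\omega\|\jet^cP\|$ when the $v_i$ belong to $M$.

A general $v\in M_K$ can be written $v=v'+v''$, with $v'\in M$ and $v''\in M_K\cap\fm^c\cD$. Then
\[
v''I_\gamma\subset\fm^c\cap(I_\gamma+\fm^K)=(I_\gamma\cap\fm^c)+\fm^K\subset\fm I_\gamma+\fm^K,
\]
so $v''\cdot y=0$. Replacing each $v_i$ by $v_i'$ therefore changes neither the left side of \eqref{eq:wedge} nor $\jet^cP$. This proves \eqref{eq:wedge} at $\omega$, for all large $K$.

Admissibility of $K$ and the best constant in \eqref{eq:wedge} depend semialgebraically on the spaces $\jet^{K+1}I_\gamma$ and $\jet^K\ker\ell_\gamma$, hence measurably on $\omega$. Admissibility and finiteness of the constant are preserved by $\tau_1$. By ergodicity, the threshold for $K$ is almost surely constant.
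\end{proof}

Fix such a $K$. Let $G_n(\omega)$ be the restriction to $E(\omega)$ of the differential of the action of $\tau_n$ on $Y$, and let $J^{(n)}(\omega)=\prod_{k=1}^nJ(S^k\omega)$.

\begin{lem}\label{lem:growth}
For almost every $\omega$ there is $C_\omega<\infty$ such that, for all $n\geq1$,
\[
\max_{j\geq0}\big\|\textstyle\bigwedge^jG_n(\omega)\big\|\leq C_\omega\,\Gamma(S^n\omega)\,e^{-\chi n}/J^{(n)}(\omega).
\]
\end{lem}
\begin{proof}
The map $\phi=\phi_{a_1}\circ\dots\circ\phi_{a_n}$ is holomorphic on the complex ball $B$ with center $x_n$ and radius $r_0$. It satisfies $\|D\phi\|\leq\lambda^{-n}$ there, and $|\det D\phi(x_n)|=J^{(n)}(\omega)$. The case $j=0$ follows.

Choose elements of $M_K$ whose images form a basis of $E(\omega)$, and let $P=v_1\wedge\dots\wedge v_j$ be a product of $j\geq1$ of them. For large $n$ the set $\phi(B)$ lies in a fixed small complex ball around $x$ on which $P$ is holomorphic. Put
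\[
P_n=\det D\phi\cdot(\tau_n)_*P=\det D\phi\cdot\textstyle\bigwedge^j(D\phi)^{-1}\,(P\circ\phi).
\]
By Jacobi's formula for the minors of an inverse matrix, each coefficient of $P_n$ is a sum of products of a minor of $D\phi$ of order $d-j$ and a coefficient of $P\circ\phi$. Hence $\sup_B|P_n|\leq C_\omega\lambda^{-n(d-j)}$. If $P(x)=0$, we gain a further factor $\lambda^{-n}$.

I claim that $P(x)=0$ when $j=d$ and $\chi>0$. Otherwise $v_1,\dots,v_d$ generate $\cD$, and so $M_K=\cD$. Let $k$ be the least order of vanishing at $x$ of an element of $I_1$. We have $k\geq1$ by Lemma \ref{lem:ideals}(b), and $k<K$ by admissibility. Thus every partial derivative of every element of $I_1$ lies in $I_1+\fm^K\subset\fm^k$. This is impossible for an element of order exactly $k$.

In all cases, Cauchy's estimates give $\|\jet^KP_n\|\leq C_\omega e^{-\chi n}$. Now apply \eqref{eq:wedge} at $S^n\omega$ to the fields $\det D\phi\cdot(\tau_n)_*v_1,\ (\tau_n)_*v_2,\dots,(\tau_n)_*v_j$, whose product is $P_n$. By \eqref{eq:linear}, the left side equals $J^{(n)}(\omega)\,|G_n(v_1\cdot y)\wedge\dots\wedge G_n(v_j\cdot y)|$.
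\end{proof}

Although $Y$ has large dimension, the distribution of $y$ extends only in the directions of $E$.

\begin{lem}\label{lem:tangent}
There is a countable measurable partition $\zeta$ such that, for almost every $\omega$,
\[
\dist\big(y(\omega')-y(\omega),E(\omega)\big)=o\big(|y(\omega')-y(\omega)|\big)
\]
as $y(\omega')\to y(\omega)$ with $\omega'$ in the atom of $\omega$.
\end{lem}
\begin{proof}
Let $G$ be the Lie group of jets, modulo $\fm^K$, of diffeomorphisms fixing the origin. Its orbits in $\bF$ are semialgebraic. Being also homogeneous, each of them is open in its closure. So they are embedded submanifolds, and two orbits that meet the same sets of a countable basis coincide. The orbit of $\Theta(\omega)$ is invariant under $S$. By ergodicity, it is almost surely one fixed orbit.\footnote{This is the classical tameness argument for algebraic actions, see \cite[Chapters 2 and 3]{Zi}.}

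The germs $F_p$, for all $p$ and $\omega$, are germs of members of one countable family of analytic functions. Indeed, $\tau_n$ is either a composition of inverse branches or the inverse of the restriction of such a composition to a rational ball. Define $\zeta$ by choosing, for each $\gamma$, finitely many members of the family whose germs at $x_0(\omega)$ are among the $F_p$ and generate $I_\gamma(\omega)$. The choice can be made measurably, since by Krull's theorem membership in an ideal is decided by jets.

Let $\omega_k$ lie in the atom of $\omega$, with $0<t_k=|y(\omega_k)-y(\omega)|\to0$. Since the orbit is embedded, $\Theta(\omega_k)=g_k\cdot\Theta(\omega)$ with $g_k\in G$ and $|g_k-\id|\leq Ct_k$. The polynomial maps $\psi_k(z)=x_0(\omega_k)+g_k(z-x)$ satisfy $y(\omega_k)=\psi_k\cdot y(\omega)$. Along a subsequence, $(\psi_k-\id)/t_k$ converges to a polynomial vector field $v$, and $(y(\omega_k)-y(\omega))/t_k\to v\cdot y$.

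It remains to check that $v\in M_K$. Let $f$ be one of the chosen generators of $I_\gamma(\omega)$. Its germ at $x_0(\omega_k)$ lies in $I_\gamma(\omega_k)$, so $\jet^K(f\circ\psi_k)\in\jet^KI_\gamma(\omega)$. Subtracting $\jet^Kf$ and dividing by $t_k$, we obtain $\jet^K(vf)\in\jet^KI_\gamma(\omega)$ in the limit. The Leibniz rule extends this to all of $I_\gamma(\omega)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:entropy}}
I follow the covering argument of Ruelle \cite{Ru}. The unbounded derivative is handled by a partition of the type used by Ma\~n\'e \cite{Ma}.

Let $b(\omega)=\lceil-\log_2J(S\omega)\rceil$. Let $\beta$ be the partition according to $a_1$, to $b$, and to the cube containing $x_1$ in the grid of side $c_02^{-b}$, where $c_0$ is a small constant. It has finite entropy, because $b$ is integrable and at most $C2^{db}$ atoms correspond to each value of $b$. Also $h_\mu(S,\alpha)\leq h_\mu(S,\beta)$.

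The least singular value of $D\phi_{a_1}(x_1)$ is at least $J(S\omega)$. So, if $c_0$ is small, $|x_1-x_1'|\leq2J(S\omega)^{-1}|x_0-x_0'|$ whenever $\omega,\omega'$ lie in the same atom of $\beta$. The linear map $f\mapsto f\circ\phi_{a_1}$ on jets, which sends $\Theta(\omega)$ to $\Theta(S\omega)$, is bounded and Lipschitz in $x_1$. Its determinant is a power of $\det D\phi_{a_1}(x_1)$. Therefore, on each atom of $\beta$,
\begin{equation}\label{eq:lip}
|y(S\omega')-y(S\omega)|\leq L(\omega)\,|y(\omega')-y(\omega)|,\qquad L=C\,(J\circ S)^{-C}\geq1,
\end{equation}
with $C$ depending on $s$ and $K$. Note that $\log L$ is integrable. Let $\beta_n=\bigvee_{k=0}^{n-1}S^{-k}\beta$. By \eqref{eq:lip}, $y\circ S$ is a function of $y$ and of the atom of $\beta$. Hence $H_\mu(\beta_n\,|\,y)\leq nH_\mu(\beta\,|\,y)$.

Let $\xi_\ve$ be the partition according to the dyadic cube of side $\ve$ containing $y$. Let $\zeta'$ be obtained from $\zeta$ by keeping finitely many atoms and merging the others into a set $Z_*$. Let $N_{n,\ve}(\omega)$ be the number of atoms of $S^{-n}\xi_\ve$ that meet the atom of $\xi_\ve\vee\beta_n\vee\zeta'$ containing $\omega$. Then
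\[
\begin{split}
n\,h_\mu(S,\beta)=h_\mu(S^n,\beta_n)&\leq H_\mu(S^{-n}\xi_\ve\,|\,\xi_\ve)+H_\mu(\beta_n\,|\,\xi_\ve)\\
&\leq H_\mu(\zeta')+2H_\mu(\beta_n\,|\,\xi_\ve)+\int\log N_{n,\ve}\,d\mu .
\end{split}
\]
By \eqref{eq:lip},
\begin{equation}\label{eq:dom}
\log N_{n,\ve}\leq C+\bar d\sum_{k=0}^{n-1}\log L\circ S^k .
\end{equation}
Letting $\ve\to0$ and setting $N_n=\limsup_{\ve\to0}N_{n,\ve}$, Fatou's lemma gives
\begin{equation}\label{eq:ruelle}
h_\mu(S,\beta)\leq\frac1nH_\mu(\zeta')+2H_\mu(\beta\,|\,y)+\int\frac1n\log N_n\,d\mu .
\end{equation}

Let $\omega\notin Z_*$, and let $\omega'$ lie in its atom of $\xi_\ve\vee\beta_n\vee\zeta'$. For small $\ve$, \eqref{eq:lip} shows that $x_n(\omega')$ is close to $x_n(\omega)$, so that $y(S^n\omega')=\tau_n\cdot y(\omega')$ with $\tau_n$ the germ of $\omega$. By Lemma \ref{lem:tangent}, $y(S^n\omega')-y(S^n\omega)$ is then within $o(\ve)$ of the image under $G_n(\omega)$ of the ball of radius $\sqrt{\bar d}\,\ve$ in $E(\omega)$. The $\ve$-neighborhood of this ellipsoid, however translated, meets at most $C\max_{j\geq0}\|\bigwedge^jG_n(\omega)\|$ cubes of side $\ve$. So Lemma \ref{lem:growth} gives
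\[
\frac1n\log N_n(\omega)\leq-\chi-\frac1n\log J^{(n)}(\omega)+\frac1n\log\Gamma(S^n\omega)+\frac1n\log C_\omega\qquad(\omega\notin Z_*).
\]
The term with $\Gamma$ tends to zero in measure, by invariance of $\mu$. The functions $\frac1n\log N_n$ are uniformly integrable, by \eqref{eq:dom}. Let $n\to\infty$ in \eqref{eq:ruelle}, using the ergodic theorem, and \eqref{eq:dom} on $Z_*$. Then let $\mu(Z_*)\to0$. The result is
\[
h_\mu(S,\beta)\leq2H_\mu(\beta\,|\,y)-\int\log J\,d\mu-\chi .
\]

Finally, let $s$ and $K=K(s)$ increase to infinity. The $\sigma$-algebras generated by the variables $y$ increase. By Krull's theorem, these variables together determine $x$ and all the pairs $(I_\gamma,\ell_\gamma)$. By Lemma \ref{lem:ideals}(c), they determine $(a_1,x_1)$, hence the atom of $\beta$. So $\beta$ is measurable mod $0$ with respect to the limit $\sigma$-algebra, and $H_\mu(\beta\,|\,y)\to0$ by martingale convergence. \qed

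\section{A smooth map with no absolutely continuous invariant measure}\label{sec:smooth}
This section proves Theorem \ref{thm:smooth}. The mechanism, a rectangle which is cut and restacked faster than it expands, is due to Tsujii \cite{Ts1}, and Buzzi \cite{Bu3} used it to rule out all a.c.i.m.'s in class $\cC^r$. To reach $\cC^\infty$, I let the rectangle follow an orbit whose points are much farther apart than the rectangle is large. All corrections to the linear map are then flat.

\subsection{The rectangles}
Define $b_j\in(\frac12,\frac58)$ by $2b_j-1=2^{-4j-4}b_{j+1}$, and fix a large $j_0$. For $j\geq j_0$, the $j$-th \emph{excursion} is the sequence of points $2^{-k}b_j$, $k=4j,4j-1,\dots,0$. Placing the excursions one after the other, we get an orbit $(\xi_n)_{n\geq0}$ of the doubling map. Below, $j$ always denotes the excursion to which $n$ belongs.

Since $2^{-4j-6}<b_j-\frac12<2^{-4j-5}$, the point $\xi_n$ is at distance at least $2^{-8j-7}$ from $0,\frac12,\frac34$ and from the rest of the orbit. So, with $\rho_n=2^{-8j-11}$, the intervals $[\xi_n-5\rho_n,\xi_n+5\rho_n]$ are disjoint.

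Call the first $2j$ times of the excursion \emph{horizontal} and \emph{vertical}, alternately and in this order, and call the other $2j+1$ times \emph{free}. Set
\[
(\delta_{n+1},t_{n+1})=\begin{cases}(\delta_n/32,\ 2t_n)&n\text{ horizontal},\\(2\delta_n,\ t_n/128)&n\text{ vertical},\\(2\delta_n,\ 2t_n)&n\text{ free}.\end{cases}
\]
One excursion multiplies $\delta$ by $2^{1-2j}$ and $t$ by $2^{1-4j}$. So we can arrange that $\delta_n=2^{-(j-1)^2}$ and $t_n=2^{-(j-1)(2j-1)}$ at the start of each excursion. Then $\delta_n=2^{-j^2+O(j)}$ and $t_n=2^{-2j^2+O(j)}$ for all $n$. Let $\kappa_n=\delta_n/96$ and
\[
R_n=\{|x-\xi_n|<\delta_n,\ |y|<t_n\}.
\]

\subsection{The map}
Let $\psi:\bR\to[0,1]$ be smooth, equal to $1$ on $[-4,4]$ and supported in $(-5,5)$. Put $\psi_n(x)=\psi((x-\xi_n)/\rho_n)$ and $\tilde\psi_n(x)=\psi(8(x-\xi_n)/\rho_n)$. Let $w_0(x)=2^{-10}e^{-(\log x)^2/10}$ for $x>0$, and $w_0(x)=0$ for $x\leq0$. Define
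\[
\begin{split}
f(x)&=-\sum_{n\text{ hor.}}\psi_n(x)\,t_n\,(x-\xi_n)/\kappa_n,\\
w&=w_0+\sum_{n\text{ hor.}}\psi_n\cdot(t_n-w_0)+\sum_{n\text{ ver.}}\psi_n\cdot(t_n/128-w_0),\\
e&=\sum_{n\text{ hor.}}\tilde\psi_n\cdot(\kappa_n,0)+\sum_{n\text{ ver.}}\tilde\psi_n\cdot(0,t_n/128).
\end{split}
\]
If $n$ is not free, then $\xi_n<2^{-2j-1}$, so the supports of the summands accumulate only at $0$. On the support of $\psi_n$, the numbers $\delta_n$ and $t_n/\delta_n$, and each derivative of $w_0$, are $O(\rho_n^k)$ for every $k$. Hence $f$, $w$ and $e$ are $\cC^\infty$ on $\bR$. For large $j_0$, the functions $f$ and $e$ are as small as we wish in $\cC^1$, we have $0<w\leq2^{-10}$ on $(0,1]$, and $\delta_n\leq\rho_n/1000$.

Define the map on the \emph{bands} $D_i$, $-128\leq i<128$, and $D_*$ by
\[
\begin{aligned}
D_i&=\{0<x<\tfrac12,\ iw(x)<y-f(x)<(i+1)w(x)\},&T&=(2x,2y)-(2i+1)e(x),\\
D_*&=\{\tfrac12<x<\tfrac34,\ |y|<128w(x)\},&T&=(2x-1,2y).
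\end{aligned}
\]
For large $j_0$, these branches send their domains into the square and satisfy (ii). Cut the rest of the square, by vertical lines and smooth graphs, into finitely many small domains of the form (i). Map each of them into $R_0$ by a homothety of ratio $2$.

\subsection{The orbits}
Consider only points whose orbit is defined forever, a set of full measure. I claim that $TR_n\subset R_{n+1}$ for every $n$.

If $n$ is free, then $x\geq2^{-2j-2}$ on $R_n$. There $f=0$, $e=0$ and $w=w_0>t_n$. So $R_n$ is covered by the bands, and $T$ acts on it as $(2x\bmod1,2y)$.

If $n$ is vertical, then on $R_n$ we have $f=0$, $w=t_n/128$ and $e=(0,w)$. The bands cover $R_n$, and on $D_i\cap R_n$ we have $|2y-(2i+1)w|<w=t_{n+1}$.

If $n$ is horizontal, then for $|x-\xi_n|\leq\rho_n$ the band $D_i$ is given by
\[
i<y/t_n+(x-\xi_n)/\kappa_n<i+1 .
\]
So the bands cover $R_n$. Take any point of $D_i$ with $|x-\xi_n|\leq\rho_n$ and $|y|<t_n$. Then $|x-\xi_n|<129\kappa_n<\rho_n/2$, so that $e(x)=(\kappa_n,0)$, and
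\[
|2(x-\xi_n)-(2i+1)\kappa_n|<3\kappa_n=\delta_{n+1}.
\]
This point is mapped into $R_{n+1}$, and the claim is proved.

Still for $n$ horizontal, take now a point of $D_i$ with $|x-\xi_n|\leq\rho_n$ and $|y|\geq t_n$. Its image $(x',y')$ satisfies $|x'-\xi_{n+1}|\leq4\rho_{n+1}$. Since $n+1$ is vertical, $f(x')=0$ and $128w(x')=t_{n+1}\leq|y'|$. The image is therefore outside the bands, and the next iterate is in $R_0$.

Consequently, an orbit which never enters $\cup_nR_n$ stays in the bands and never has $|x-\xi_n|\leq\rho_n$ with $n$ horizontal. Its first coordinate is then an orbit of the doubling map which avoids $(\frac34,1)$. Such points form a null set.

Almost every orbit thus enters some $R_n$ and then runs through $R_{n+1},R_{n+2},\dots$. These rectangles shrink, and for each $\ve>0$ only a bounded number of the $4j+1$ points of an excursion exceed $\ve$. This gives (iii). By Birkhoff's theorem, an a.c.i.m.\ would have to equal $\delta_{(0,0)}$, which is absurd. \qed

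\appendix
\section{Subanalytic sets and the space $V$}\label{sec:app}
The facts gathered here are standard. I use Gabrielov's theorem \cite[Theorem 3.14]{BiM}: the fibers of a bounded subanalytic subset of $\bR^k\times\bR^l$, over the points of $\bR^k$, have a uniformly bounded number of connected components.

\begin{lem}\label{lem:geo}
For $\ve\leq1$, the $\ve$-neighborhoods of $\partial U_a$ and of $\partial\Omega$ have measure at most $C\ve$. In the setting of Section \ref{sec:LY}, the number of points $u$ with $\dist(u,U_a)\leq r_0$, $\phi_a(u)=x$ and $J_a(u)\neq0$ is bounded independently of $x$.
\end{lem}
\begin{proof}
The sets $\partial U_a$ and $\phi_a(\partial U_a)$ are compact, subanalytic and null. Let $Z$ be one of them and let $Z_i=Z+[-\ve,\ve]^i\times\{0\}$. The sections of $Z_{i-1}$ by lines in the $i$-th coordinate direction have a number of components bounded independently of the line and of $\ve$. Hence $m(Z_i)\leq m(Z_{i-1})+C\ve$, and $m(Z_d)\leq C\ve$.

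For the second statement, restrict $\phi_a$ to a finite union of closed cubes lying between the $r_0$- and the $2r_0$-neighborhood of $U_a$. The points in question are isolated in the fiber over $x$, so they are components of it.
\end{proof}

\begin{lem}\label{lem:V}
$V$ is a Banach space whose closed unit ball is compact in $L^1$, and $\|h\|_\infty+\|h\|_{BV}\leq C\|h\|_V$. Every real $h\in V$ coincides almost everywhere with a lower semicontinuous function.
\end{lem}
\begin{proof}
For almost all $x$ and almost all $x'\in B(x,1)$ we have $|h(x)|\leq|h(x')|+\osc(h,B(x',1))$. Averaging over $x'$ bounds $\|h\|_\infty$. For $|w|\leq\frac12$ we have $\int|h(x+w)-h(x)|\,dx\leq2|w|\,|h|_V$, which bounds the variation. Compactness and completeness follow, because $BV$ embeds compactly in $L^1$ and, by Fatou's lemma, $|\cdot|_V$ is lower semicontinuous for almost everywhere convergence.

Finally, $h_*(x)=\lim_{\ve\to0}\operatorname{ess\,inf}_{B(x,\ve)}h$ is lower semicontinuous, and $\|h-h_*\|_1\leq\ve|h|_V$ for every $\ve\leq1$.
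\end{proof}

\begin{thebibliography}{BMD}
\bibitem[BC]{BC} V. Baladi, R. Castorrini, \emph{Thermodynamic formalism for piecewise expanding maps in finite dimension}, Discrete Contin. Dyn. Syst. (2024), arXiv:2304.05910.
\bibitem[BiM]{BiM} E. Bierstone, P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.
\bibitem[Bu1]{Bu1} J. Buzzi, \emph{Absolutely continuous invariant measures for generic multi-dimensional piecewise affine expanding maps}, Internat. J. Bifur. Chaos 9 (1999), 1743--1750.
\bibitem[Bu2]{Bu2} J. Buzzi, \emph{Absolutely continuous invariant probability measures for arbitrary expanding piecewise $\bR$-analytic mappings of the plane}, Ergodic Theory Dynam. Systems 20 (2000), 697--708.
\bibitem[Bu3]{Bu3} J. Buzzi, \emph{No or infinitely many a.c.i.p.\ for piecewise expanding $C^r$ maps in higher dimensions}, Comm. Math. Phys. 222 (2001), 495--501.
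\bibitem[BMD]{BMD} J. Buzzi, V. Maume-Deschamps, \emph{Decay of correlations for piecewise invertible maps in higher dimensions}, Israel J. Math. 131 (2002), 203--220.
\bibitem[Co]{Co} W. Cowieson, \emph{Absolutely continuous invariant measures for most piecewise smooth expanding maps}, Ergodic Theory Dynam. Systems 22 (2002), 1061--1078.
\bibitem[Es]{Es} P. Eslami, \emph{On piecewise expanding maps}, arXiv:1711.09245.
\bibitem[GB]{GB} P. G\'ora, A. Boyarsky, \emph{Absolutely continuous invariant measures for piecewise expanding $C^2$ transformations in $\bR^N$}, Israel J. Math. 67 (1989), 272--286.
\bibitem[He]{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.
\bibitem[Ke]{Ke} G. Keller, \emph{Generalized bounded variation and applications to piecewise monotonic transformations}, Z. Wahrsch. Verw. Gebiete 69 (1985), 461--478.
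\bibitem[LLY]{LLY} A. Lasota, T.-Y. Li, J. A. Yorke, \emph{Asymptotic periodicity of the iterates of Markov operators}, Trans. Amer. Math. Soc. 286 (1984), 751--764.
\bibitem[LY]{LY} A. Lasota, J. A. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. 186 (1973), 481--488.
\bibitem[Li]{Li} C. Liverani, \emph{Multidimensional expanding maps with singularities: a pedestrian approach}, Ergodic Theory Dynam. Systems 33 (2013), 168--182, arXiv:1110.2001.
\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981), 95--102.
\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.
\bibitem[Ru]{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978), 83--87.
\bibitem[Sa]{Sa} B. Saussol, \emph{Absolutely continuous invariant measures for multidimensional expanding maps}, Israel J. Math. 116 (2000), 223--248.
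\bibitem[Th]{Th} D. Thomine, \emph{A spectral gap for transfer operators of piecewise expanding maps}, Discrete Contin. Dyn. Syst. 30 (2011), 917--944.
\bibitem[Ts1]{Ts1} M. Tsujii, \emph{Piecewise expanding maps on the plane with singular ergodic properties}, Ergodic Theory Dynam. Systems 20 (2000), 1851--1857.
\bibitem[Ts2]{Ts2} M. Tsujii, \emph{Absolutely continuous invariant measures for piecewise real-analytic expanding maps on the plane}, Comm. Math. Phys. 208 (2000), 605--622.
\bibitem[Ts3]{Ts3} M. Tsujii, \emph{Absolutely continuous invariant measures for expanding piecewise linear maps}, Invent. Math. 143 (2001), 349--373.
\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.
\bibitem[Zi]{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
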